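# Long-Time Guarantees for the Finite Kuramoto Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Kuramoto model with $N$ oscillators over time intervals of any length. Kopell asked in 1986 whether Kuramoto's predictions for $N=\infty$ can be proved for finite $N$. In Strogatz's formulation, the order parameter $r$ should spend most of its time within $O(N^{-1/2})$ of Kuramoto's value. We prove that (i) this is true for every coupling below Kuramoto's threshold and for *every* initial condition, and the order $N^{-1/2}$ is exact in mean square; and (ii) the long-time root mean square of $r$ is $O(N^{-1/5})$ at the threshold, and exceeds Kuramoto's value by at most $O(N^{-1/2})$ above it. Matching lower bounds in (ii) are not proved. We also show that, in the continuum model below the threshold, $r$ tends to zero from every initial measure. The proofs attach tracking variables to the oscillators and combine them into a Lyapunov function.

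**Key words.** Kuramoto model, synchronization, finite-size fluctuations, Lyapunov function, tracking variables, nonlinear Plancherel identity

## 1. Introduction

The Kuramoto model [1] is the system

$$
\dot\theta_j=\omega_j+\frac KN\sum_{k=1}^N\sin(\theta_k-\theta_j),\qquad j=1,\dots,N, \tag{K}
$$

where $\theta_j$ is the phase of oscillator $j$, $K>0$ is the coupling strength, and the natural frequencies $\omega_j$ are drawn from a density $g$. Coherence is measured by the order parameter

$$
Z(t)\triangleq\frac1N\sum_{j=1}^Ne^{i\theta_j(t)},\qquad r(t)\triangleq|Z(t)|.
$$

System (K) is the standard model of synchronization among heterogeneous agents. It is used for biological rhythms, Josephson arrays, power networks and multi-agent control; see [2, 3].

For even unimodal $g$, Kuramoto set $N=\infty$, assumed that $r$ is constant, and found the threshold $K_c=2/(\pi g(0))$. His prediction for $r$ is $r_\infty=0$ when $K<K_c$. When $K>K_c$, it is the positive solution of

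$$
1=K\int_{-1}^1\sqrt{1-u^2}\;g(Kr_\infty u)\,du. \tag{1.1}
$$

**Main objective:** In her 1986 Bowen lectures, Kopell asked for a rigorous version of this analysis at large finite $N$. One cannot expect $r(t)$ to converge: already for $K=0$, typical trajectories return close to $r=1$ infinitely often. Strogatz [2] records the question as a main unsolved problem about (K), and suggests the following form for the answer.

> **The finite-$N$ problem.** Show that, for large $N$, most frequency samples and most initial phases, $|r(t)-r_\infty|=O(N^{-1/2})$ during a large fraction of the time.

This paper solves the problem for all $K<K_c$. For $K\ge K_c$, it proves upper bounds of the predicted orders.

### 1.1. Literature review

#### 1.1.1. The continuum limit

**Local results:** The linear theory of the incoherent state is due to Strogatz, Mirollo and Matthews [4]. Its nonlinear stability for $K<K_c$, under small and regular perturbations, was proved by Chiba [5], by Fernandez, Gérard-Varet and Giacomin [6], and by Dietert [7]. Local stability of partially locked states is established in [8].

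**Global results:** Ott and Antonsen [9] found an invariant manifold on which the dynamics can be solved for Lorentzian $g$. The closest result to ours is Dietert's energy estimate [7]. It gives global damping for sufficiently regular data when $K<2/\int_0^\infty|\hat g|$. This range reaches $K_c$ when $\hat g\ge0$, as for Gaussian and Lorentzian laws, and is smaller otherwise. It does not cover finite $N$, since the Fourier transform of an atomic frequency law is not integrable.

#### 1.1.2. The finite model

**• Mean-field approximation:** System (K) converges to the continuum model on bounded time intervals [10]. The Gronwall bound on the error grows exponentially, so it gives no information beyond times of order $\log N$.

**• Strong coupling:** Results valid for all time are known when the coupling is strong enough to lock all oscillators [3, 11] or to trap a cluster of them [11, 12, 13]. They give sufficient conditions for synchronization, and do not exclude it below $K_c$.

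**• Fluctuation theory:** Formal expansions predict $r\sim N^{-1/2}$ for $K<K_c$ [14, 15]. For independent frequencies, scaling arguments and simulations give $r\sim N^{-1/5}$ at $K=K_c$ [16].

We know of no earlier proof that the infinite-time average of $r$ even tends to zero, as $N\to\infty$, throughout the range $K<K_c$.

### 1.2. Major results

Write $\langle f\rangle_T\triangleq\frac1T\int_0^Tf\,dt$. Below, $Y$ is a random variable that depends on the frequencies only, with $\mathbb EY\le C$ uniformly in $N$. All upper bounds hold simultaneously for all initial phases and all $T>0$. The assumptions on $g$ are stated in Sec. 2; Gaussian and Lorentzian laws satisfy all of them.

#### 1.2.1. Below the threshold

For $K<K_c$ we prove the following.

**(i)** One has $\langle r^2\rangle_T\le Y/N+C/T$. For almost all initial phases, also $\liminf_T\langle r^2\rangle_T\ge1/N$. See Theorem 4.7.

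**(ii)** If the frequencies are equally spaced quantiles of $g$, then $\limsup_T\langle r^2\rangle_T\le 2/(N(1-K/K_c)^2)$. See Theorem 4.1.

**(iii)** In the continuum model, $r(t)\to0$ from every initial measure, with no smallness or regularity condition. See Theorem 3.5.

In structure, the proof resembles the analysis of gradient tracking by Daneshmand, Scutari and Kungurtsev [17]. There, each agent carries an auxiliary variable that tracks a network average, and the sum of these variables obeys an exact identity. Three quantities, none of which need decrease, are then weighted so that their sum does. Unstable behavior is discarded separately, as a null set of initializations. Our proof for (K) rests on three facts.

**Fact 1 (informal):** Attach to each real frequency $\omega$ a variable driven by $Z$, and let $\gamma(\omega)\ge0$ be the rate at which it approaches the unit circle. Then $\int\gamma=\frac\pi2K^2\langle r^2\rangle_T$ (Lemma 3.1).

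**Fact 2 (informal):** Up to $O(1/T)$, the quantity $K\langle r^2\rangle_T$ is at most $\frac1N\sum_j\gamma(\omega_j)$ (Proposition 3.4).

**Fact 3 (informal):** However large $T$ is, $\gamma$ has no tall narrow peaks (Lemma 3.2). Hence $\frac1N\sum_j\gamma(\omega_j)$ cannot be much larger than $\|g\|_\infty\int\gamma$, although $\gamma$ depends on the sample (Proposition 4.5).

Together they give $\langle r^2\rangle_T\le(K/K_c)\langle r^2\rangle_T+\text{error}$.

Several ingredients are classical. The tracking variables solve the Riccati equation of [9, 18]. Fact 1 is the nonlinear Plancherel identity for Dirac and Krein systems [19, 20]. Lemma 3.2 is a finite-time form of the link between Lyapunov exponent and rotation number [21, 22]. Fact 3 is in the spirit of the large sieve [23]. The lower bound $1/N$ follows from the phase-volume argument used by Ha and Ryoo [11]. We include proofs of all of these in the form needed.

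#### 1.2.2. At and above the threshold

**(i)** For $K>K_c$, one has $\langle r^2\rangle_T^{1/2}\le r_\infty+Y/\sqrt N+C/T$, and $r_\infty$ cannot be replaced by a smaller constant. See Theorem 5.4.

**(ii)** For $K=K_c$, one has $\langle r^2\rangle_T\le YN^{-2/5}+CT^{-1/2}$. This is the exponent predicted in [16]. See Theorem 5.5.

We do not prove that typical trajectories attain these two bounds as $T\to\infty$. In particular, the lower half of the finite-$N$ problem for $K>K_c$ remains open.

### 1.3. Paper organization

Sec. 2 states the assumptions. Sec. 3 constructs the tracking variables and the Lyapunov function. Sec. 4 treats $K<K_c$, and Sec. 5 treats $K\ge K_c$. Two facts about Kuramoto's stationary state are proved in the Appendix.

### 1.4. Notation

The Poisson kernel is $P_s(x)\triangleq s/(\pi(x^2+s^2))$. For a function or a finite measure $f$ on $\mathbb R$, we write $f_s\triangleq P_s*f$. We use the elementary facts

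$$
P_s*P_y=P_{s+y},\qquad P_s\le\frac1{\pi s},\qquad|\partial_sP_s|\le\frac{P_s}s,\qquad\partial_sP_s(x)\ge0\ \text{ for }|x|\ge s. \tag{1.2}
$$

The Fourier transform is $\hat f(\xi)=\int e^{-i\xi x}f(x)\,dx$, so that $\hat P_s(\xi)=e^{-s|\xi|}$. The norm of $L^p(\mathbb R)$ is $\|\cdot\|_p$. For an interval $I$, the concentric interval of twice its length is $2I$.

Constants $c,C>0$ may change from line to line. They are absolute in Secs. 4.2 and 5.2, and depend only on $K$ and $g$ elsewhere. The letter $Y$ denotes nonnegative random variables determined by the frequencies. They never depend on the initial phases, on $T$, or on the function $\gamma$ being estimated.

## 2. Model & frequency setting

We treat the finite and continuum models together. Let $\mu$ be a probability measure on pairs $(\vartheta,\omega)$ of initial phase and frequency, and let $\nu$ be its frequency marginal. The dynamics is

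$$
\dot\theta=\omega+K\operatorname{Im}\big(Z(t)e^{-i\theta}\big),\qquad\theta(0)=\vartheta,\qquad Z(t)=\int e^{i\theta(t;\vartheta,\omega)}\,d\mu. \tag{2.1}
$$

Picard iteration on $Z$ gives a unique global solution. We have $|Z|\le1$. Moreover, $Z$ is uniformly continuous, because $|Z(t+\tau)-Z(t)|\le\int\min\{2,(|\omega|+K)\tau\}\,d\nu$.

System (K) is the case where $\mu$ is an empirical measure; then $\nu=\nu_N\triangleq\frac1N\sum_j\delta_{\omega_j}$. The continuum model is the case $d\nu=g\,d\omega$.

**Assumption 2.1.** The frequencies $\omega_1,\dots,\omega_N$ are independent, with a common bounded density $g$.

For any bounded density we set $K_c\triangleq2/(\pi\|g\|_\infty)$. No further condition is needed for $K<K_c$. For $K\ge K_c$ we use Kuramoto's hypothesis, under which $K_c$ is his threshold.

**Assumption 2.2.** The density $g$ is even, nonincreasing on $[0,\infty)$, and continuous at $0$.

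At $K=K_c$ we also need a nondegenerate peak.

**Assumption 2.3.** There is $c_0>0$ such that $g(0)-g(\omega)\ge c_0\min\{\omega^2,1\}$ for all $\omega$.

Under Assumption 2.2, define

$$
\Psi(R)\triangleq\int_{-1}^1\sqrt{1-u^2}\,g(Ru)\,du .
$$

For $K>K_c$, the equation $\Psi(R)=1/K$ has a unique solution $R_\infty=Kr_\infty\in(0,K]$, and

$$
\Psi(R)\le\frac1K-c\,(R-R_\infty)\qquad\text{for }R_\infty\le R\le K. \tag{2.2}
$$

These facts are checked in Appendix A.1.

## 3. Tracking the mean field

Fix a solution of (2.1). Throughout this section, $Z$ is regarded as a given function of time.

### 3.1. The tracking variables

For $\lambda=\omega+iy$ with $y\ge0$, consider the equation

$$
\dot\zeta=i\lambda\zeta+\frac K2\big(Z-\bar Z\zeta^2\big). \tag{3.1}
$$

An oscillator $z=e^{i\theta}$ of frequency $\omega$ solves (3.1) with $\lambda=\omega$. Every solution of (3.1) satisfies

$$
\frac d{dt}\big(1-|\zeta|^2\big)=2y|\zeta|^2-K\operatorname{Re}(\bar Z\zeta)\big(1-|\zeta|^2\big). \tag{3.2}
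$$

Hence the open and the closed unit disc are forward invariant. Solutions that start in the closed disc are global, and they depend holomorphically on $\lambda$ and $\zeta(0)$.

The *tracking variable* $m(\lambda,t)$ is the solution with $m(\lambda,0)=0$. It does not act back on the oscillators. For real $\omega$ and a fixed $T>0$, define

$$
h(\omega,t)\triangleq-\log\big(1-|m(\omega,t)|^2\big)\ge0,\qquad\Gamma(\lambda)\triangleq K\int_0^T\bar Z(t)\,m(\lambda,t)\,dt.
$$

By (3.2),

$$
\partial_th=K\operatorname{Re}(\bar Zm), \tag{3.3}
$$

so $\operatorname{Re}\Gamma(\omega)=h(\omega,T)$. The function $\Gamma$ is holomorphic in the upper half-plane, continuous up to the boundary, and bounded by $KT$. It is therefore the Poisson integral of its boundary values. In particular,

$$
\operatorname{Re}\Gamma(\omega+iy)=\big(P_y*h(\cdot,T)\big)(\omega). \tag{3.4}
$$

The first lemma computes the total of $h$ over all frequencies.

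**Lemma 3.1.** *For every $T>0$,*

$$
\int_{\mathbb R}h(\omega,T)\,d\omega=\frac{\pi K^2}2\int_0^Tr^2\,dt.
$$

*Proof.* By (3.4) and monotone convergence, $y\operatorname{Re}\Gamma(iy)\to\frac1\pi\int h(\omega,T)\,d\omega$ as $y\to\infty$. On the other hand,

$$
m(iy,t)=\frac K2\int_0^te^{-y(t-\tau)}\big(Z(\tau)-\bar Z(\tau)m(iy,\tau)^2\big)\,d\tau.
$$

This gives $|m(iy,t)|\le K/y$. Since $Z$ is continuous, it then gives $y\,m(iy,t)\to KZ(t)/2$ for every $t>0$. By dominated convergence, $y\Gamma(iy)\to\frac{K^2}2\int_0^Tr^2dt$. ∎

The second lemma bounds the amount by which $h$ can exceed its local averages.

**Lemma 3.2.** *For all $T,y>0$, one has $h(\cdot,T)\le P_y*h(\cdot,T)+yT$.*

*Proof.* For real $\omega$, let $\theta(t;\vartheta,\omega)\in\mathbb R$ solve the first equation of (2.1), with the given $Z$. Apply the mean value property to the holomorphic map $\zeta(0)\mapsto\zeta(t)$. It gives

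$$
\frac1{2\pi}\int_0^{2\pi}e^{i\theta(t;\vartheta,\omega)}\,d\vartheta=m(\omega,t).
$$

Integrating the equation for $\theta$ in $t$ and averaging in $\vartheta$, we get

$$
\frac1{2\pi}\int_0^{2\pi}\big(\theta(T;\vartheta,\omega)-\vartheta\big)\,d\vartheta=\omega T-\operatorname{Im}\Gamma(\omega).
$$

The left side is nondecreasing in $\omega$, by comparison for scalar differential equations. Thus $\operatorname{Im}\Gamma'\le T$ on $\mathbb R$.

The derivative $n=\partial_\lambda m$ solves $\dot n=im+(i\lambda-K\bar Zm)n$ with $n(0)=0$. Hence $|n|\le te^{Kt}$, and $\Gamma'$ is bounded and continuous on the closed upper half-plane. By the Poisson formula, $\operatorname{Im}\Gamma'\le T$ there too. Consequently,

$$
\partial_y\operatorname{Re}\Gamma(\omega+iy)=-\operatorname{Im}\Gamma'(\omega+iy)\ge-T.
$$

Integrate in $y$ and use (3.4). ∎

After division by $T$, the function $h(\cdot,T)$ therefore lies in a class that does not depend on $T$.

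**Definition 3.3 (Admissible profiles).** *The class $\mathcal C$ consists of the continuous integrable functions $\gamma:\mathbb R\to[0,\infty)$ such that $\gamma\le\gamma_y+y$ for all $y>0$. We write $A\triangleq\int\gamma$ for the mass of $\gamma$.*

### 3.2. Lyapunov function

For an oscillator $z=e^{i\theta}$ of frequency $\omega$, define the tracking error

$$
d\triangleq\log\frac{|z-m(\omega,t)|^2}{(1-|m(\omega,t)|^2)^2}.
$$

Since $|z-m|\ge1-|m|$, we have $d\ge-2\log(1+|m|)\ge-\log4$. Given a weight $G>0$, let

$$
L(t)\triangleq G\int_{\mathbb R}h(\omega,t)\,d\omega-\int h(\omega,t)\,d\nu+\int d\;d\mu. \tag{3.5}
$$

Neither of the last two terms need be monotone. In their sum, however, the terms containing $m$ cancel from the derivative.

**Proposition 3.4.** *Every solution of (2.1) satisfies*

$$
L(T)=-K\Big(1-\frac{\pi KG}2\Big)\int_0^Tr^2\,dt. \tag{3.6}
$$

*Moreover, for every $T>0$ the function $\gamma\triangleq h(\cdot,T)/T$ belongs to $\mathcal C$, and*

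$$
A=\frac\pi2K^2\langle r^2\rangle_T,\qquad K\langle r^2\rangle_T\le\int\gamma\,d\nu+\frac{\log4}T. \tag{3.7}
$$

*Proof.* Since $z$ and $m$ solve the same equation,

$$
\frac d{dt}(z-m)=\Big(i\omega-\frac K2\bar Z(z+m)\Big)(z-m).
$$

Now $d-h=\log|z-m|^2+h$. Together with (3.3), this yields

$$
\frac d{dt}(d-h)=-K\operatorname{Re}\big(\bar Z(z+m)\big)+K\operatorname{Re}(\bar Zm)=-K\operatorname{Re}(\bar Zz).
$$

Both $d$ and $h$ vanish at $t=0$, and $\int z\,d\mu=Z$. Therefore, at time $T$,

$$
\int d\;d\mu-\int h\,d\nu=-K\int_0^Tr^2\,dt. \tag{3.8}
$$

Equation (3.6) follows from (3.8) and Lemma 3.1. The inequality in (3.7) follows from (3.8) and $d\ge-\log4$. The remaining claims are Lemmas 3.1 and 3.2. ∎

### 3.3. Global stability of incoherence in the continuum

**Theorem 3.5.** *Let $d\nu=g\,d\omega$ with $g$ bounded, and let $K<K_c$. For every initial measure $\mu$ with this marginal,*

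$$
\int_0^\infty r^2\,dt\le\frac{\log4}{K(1-K/K_c)},\qquad\lim_{t\to\infty}r(t)=0.
$$

*Proof.* Take $G=\|g\|_\infty$ in (3.5). Then $L\ge-\log4$, and (3.6) gives the integral bound. Since $r$ is uniformly continuous, it tends to zero. ∎

**Remark 3.6 (Comparison with [7]).** Fourier inversion gives $\pi\|g\|_\infty\le\int_0^\infty|\hat g|$. Hence the range $K<K_c$ contains that of the global estimate in [7]. It reaches Kuramoto's threshold for every even unimodal density. For the uniform law, for instance, $\hat g$ is not integrable and the earlier range is empty.

## 4. Below the threshold

For finite $N$, the first two terms of $L$ can have a negative sum, because $h$ may peak at the points $\omega_j$. We control this loss uniformly over $\mathcal C$.

### 4.1. Separated frequencies

**Theorem 4.1.** *Suppose that $|\omega_j-\omega_k|\ge1/(NG)$ for all $j\ne k$, and that $\delta\triangleq1-\pi KG/2>0$. Then every solution of (K) satisfies*

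$$
\langle r^2\rangle_T\le\frac2{\delta^2N}+\frac{2\log4}{\delta KT}\qquad\text{for all }T>0.
$$

*Proof.* Order the frequencies and fix $x$. The function $f(\omega)=P_y(x-\omega)$ is unimodal, so $f\ge\min\{f(\omega_j),f(\omega_{j+1})\}$ on $[\omega_j,\omega_{j+1}]$. These minima run through all the values $f(\omega_j)$ except a largest one. Hence

$$
\sum_jf(\omega_j)\le NG+\frac1{\pi y}.
$$

For $\gamma\in\mathcal C$, it follows that

$$
\int\gamma\,d\nu_N\le\int\gamma_y\,d\nu_N+y\le GA+\frac A{\pi Ny}+y.
$$

The infimum of the right side over $y$ is $GA+2\sqrt{A/(\pi N)}$. Insert this in (3.7) and write $\rho=\langle r^2\rangle_T$. We obtain

$$
\delta\rho\le\sqrt{\frac{2\rho}N}+\frac{\log4}{KT}\le\frac{\delta\rho}2+\frac1{\delta N}+\frac{\log4}{KT},
$$

which is the claim. ∎

The quantiles of $g$ at the levels $(j-\frac12)/N$ are separated by $1/(N\|g\|_\infty)$. For them, $\delta=1-K/K_c$.

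**Remark 4.2 (The condition $\delta>0$ is sharp).** Take $\omega_j=-1+(2j-1)/N$, the case studied in [24]. Here $G=1/2$, so Theorem 4.1 covers $K<4/\pi$.

Let $K>4/\pi$, and put $S(R)=\frac1N\sum_j\sqrt{1-\omega_j^2/R^2}$. Concavity gives $S(1)\ge\pi/4>1/K$, while $S(K)\le1$. Hence $S(R)=R/K$ for some $R\in[1,K]$. The phases $\theta_j=\arcsin(\omega_j/R)$ then form an equilibrium with $r\ge\pi/4$, for every $N$.

### 4.2. Bounding the sampling error

Independent frequencies form clumps, and a uniform bound on $P_y*\nu_N$ would lose a factor $\log N$. We avoid this loss by working scale by scale.

**Lemma 4.3.** *Let $\gamma\in\mathcal C$ and $s>0$. Then*

(i) $\|\gamma\|_\infty\le2\sqrt{A/\pi}$;

(ii) $\partial_s\gamma_s\ge-1$;

(iii) $\|\partial_s\gamma_s\|_1\le A/s$ *and* $\|\partial_s\gamma_s\|_2^2\le A/s$.

*Proof.* For (i), minimize the bound $\gamma\le A/(\pi y)+y$ over $y$. For (ii), convolve the defining inequality with $P_s$ to get $\gamma_s\le\gamma_{s+y}+y$, and let $y\to0$.

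The $L^1$ bound in (iii) follows from (1.2). By Plancherel's theorem and (ii),

$$
\frac1{2\pi}\int|\xi|e^{-2s|\xi|}|\hat\gamma|^2\,d\xi=-\int\gamma_s\,\partial_s\gamma_s\le A.
$$

Letting $s\to0$ gives $\frac1{2\pi}\int|\xi||\hat\gamma|^2\le A$. Since $|\xi|e^{-2s|\xi|}\le1/s$, we conclude that

$$
\|\partial_s\gamma_s\|_2^2=\frac1{2\pi}\int\xi^2e^{-2s|\xi|}|\hat\gamma|^2\,d\xi\le\frac As.\qquad∎
$$

Let Assumption 2.1 hold. Fix a Borel set $I$ and a number $G>0$ such that $g\le G$ on $I$. Let $e$ be the restriction to $I$ of the signed measure $\nu_N-g\,d\omega$, and set

$$
p\triangleq\int_Ig,\qquad y_0\triangleq\frac1{NG},\qquad Q(s)\triangleq\|s\,\partial_se_s\|_4.
$$

**Lemma 4.4.** *For $s\ge y_0$,*

$$
\mathbb E\,Q(s)^4\le\frac{pG}{(Ns)^2}. \tag{4.1}
$$

*Moreover, every $\gamma\in\mathcal C$ satisfies*

$$
\int_I\gamma\,d\nu_N\le\int_Ig\,\gamma_{2y_0}+2y_0\,\nu_N(I)+4\int_{y_0}^\infty\|\partial_s\gamma_s\|_{4/3}\,Q(s)\,ds. \tag{4.2}
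$$

*Proof.* For fixed $x$, the quantity $s\partial_se_s(x)$ is the centered average of the independent variables

$$
U_j=\mathbf 1_I(\omega_j)\,s\,\partial_sP_s(x-\omega_j).
$$

Put $q=P_s*(g\mathbf 1_I)$, so that $q\le G$ and $\int q=p$. By (1.2), $\mathbb EU_j^2\le q(x)/(\pi s)$ and $\mathbb EU_j^4\le q(x)/(\pi s)^3$. Expanding the fourth power gives

$$
\mathbb E\,|s\partial_se_s(x)|^4\le\frac{3q(x)^2}{(\pi Ns)^2}+\frac{16\,q(x)}{(\pi Ns)^3}.
$$

Integrate in $x$. Then (4.1) follows from $1/(Ns)\le G$ and $3/\pi^2+16/\pi^3<1$.

Next, let $\varphi(s)\triangleq\int\gamma_{2s}\,de$. Since $\gamma\le\gamma_{2y_0}+2y_0$,

$$
\int_I\gamma\,d\nu_N\le\int_Ig\,\gamma_{2y_0}+2y_0\,\nu_N(I)+\varphi(y_0).
$$

Taking Fourier transforms shows that $\frac{d^2}{ds^2}P_{2s}=4\,\partial_sP_s*\partial_sP_s$. These kernels are even, so

$$
\varphi''(s)=4\int\partial_s\gamma_s\;\partial_se_s\,dx.
$$

By (1.2), $\varphi(s)$ and $s\varphi'(s)$ vanish as $s\to\infty$. Hence $\varphi(y_0)=\int_{y_0}^\infty(s-y_0)\varphi''(s)\,ds$, and Hölder's inequality gives (4.2). ∎

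We now estimate the last integral in (4.2). For $y\ge y_0$, put $X_y\triangleq\int_y^\infty s^{-3/4}Q(s)\,ds$. Minkowski's inequality and (4.1) give

$$
\mathbb EX_y^4\le\frac{256\,pG}{N^2y}. \tag{4.3}
$$

The interpolation inequality

$$
\|f\|_{4/3}\le\|f\|_1^{1/2}\|f\|_2^{1/2} \tag{4.4}
$$

and Lemma 4.3(iii) give $\|\partial_s\gamma_s\|_{4/3}\le(A/s)^{3/4}$. By Young's inequality, for every $\varepsilon>0$,

$$
4\int_y^\infty\|\partial_s\gamma_s\|_{4/3}\,Q(s)\,ds\le4A^{3/4}X_y\le\varepsilon A+\frac{27X_y^4}{\varepsilon^3}. \tag{4.5}
$$

**Proposition 4.5.** *In the setting above, let $0<\varepsilon\le G$. There is $Y$ with $\mathbb EY\le CG^2/(N\varepsilon^3)$ such that*

$$
\int_I\gamma\,d\nu_N\le\int_Ig\,\gamma_{2y_0}+\varepsilon A+Y\qquad\text{for all }\gamma\in\mathcal C.
$$

*Proof.* Take $Y=2y_0+27X_{y_0}^4/\varepsilon^3$, and combine (4.2), (4.3) and (4.5). ∎

### 4.3. A lower bound for almost all initial phases

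The flow expands volume wherever $r^2<1/N$. For this reason, only a null set of trajectories can stay below that level on average; cf. [11].

**Proposition 4.6.** *For arbitrary frequencies, every $K>0$, and Lebesgue-almost every initial condition,*

$$
\liminf_{T\to\infty}\langle r^2\rangle_T\ge\frac1N.
$$

*Proof.* The divergence of the vector field in (K) is

$$
-\frac KN\sum_{j\ne k}\cos(\theta_k-\theta_j)=K(1-Nr^2).
$$

The time-$T$ map is a diffeomorphism of the torus. Its Jacobian $\exp\big(KT(1-N\langle r^2\rangle_T)\big)$ therefore has mean one under normalized Lebesgue measure. By Markov's inequality, the set where $N\langle r^2\rangle_T\le1-\eta$ has measure at most $e^{-K\eta T}$.

Apply the Borel–Cantelli lemma along integer $T$, for a sequence $\eta\downarrow0$. The conclusion extends to real $T$ because $r\le1$. ∎

### 4.4. Main result

**Theorem 4.7.** *Let Assumption 2.1 hold, and let $0<K<K_c$.*

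(i) *[upper bound]: There is $Y$ with $\mathbb EY\le C$ such that, for all initial phases and all $T>0$,*

$$
\langle r^2\rangle_T\le\frac YN+\frac CT.
$$

(ii) *[exact order]: For almost all initial phases,*

$$
\frac1N\le\liminf_{T\to\infty}\langle r^2\rangle_T\le\limsup_{T\to\infty}\langle r^2\rangle_T\le\frac YN.
$$

(iii) *[the finite-$N$ problem]: Let $\eta\in(0,1)$. With probability at least $1-\eta$ over the frequencies, the following holds for every solution and every time interval of length at least $N$: the inequality*

$$
r(t)\le\frac{C}{\eta\sqrt N}
$$

*is satisfied on a fraction at least $1-\eta$ of that interval.*

*Proof.* Put $G=\|g\|_\infty$ and $\delta=1-K/K_c$. Apply Proposition 4.5 with $I=\mathbb R$ and $\varepsilon=\delta G/2$, and call the resulting variable $Y_0$. Then $\mathbb EY_0\le C/N$.

Let $\gamma$ be the profile in Proposition 3.4. We have

$$
\int g\,\gamma_{2y_0}\le GA=(1-\delta)K\langle r^2\rangle_T,\qquad\varepsilon A\le\frac\delta2K\langle r^2\rangle_T.
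$$

Thus (3.7) gives

$$
\frac{\delta K}2\langle r^2\rangle_T\le Y_0+\frac{\log4}T.
$$

This proves (i). Part (ii) follows from (i) and Proposition 4.6.

For (iii), Markov's inequality gives $Y\le C/\eta$ with probability at least $1-\eta$. System (K) is autonomous, and (i) holds for all initial phases. Hence, on this event, the average of $r^2$ over any interval of length at least $N$ is at most $2C/(\eta N)$. Now apply Markov's inequality in time. ∎

## 5. At and above the threshold

For $K\ge K_c$, the bound $\int g\gamma\le\|g\|_\infty A$ is too weak. We first find the best bound for a given mass. We then sharpen the sampling estimate by localizing it.

### 5.1. Semicircular profiles are extremal

The next lemma is a comparison of Talenti type for the half-Laplacian; see [25] for general results of this kind. In the present case, a maximum principle suffices.

**Lemma 5.1.** *Let Assumption 2.2 hold, and let $\gamma\in\mathcal C$ have mass $A=\pi R^2/2$. Then $\int g\gamma\le R^2\Psi(R)$.*

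*Proof.* We may assume $R>0$. Let $\sigma(\omega)\triangleq\sqrt{(R^2-\omega^2)_+}$. Then $\int\sigma=A$ and $\int g\sigma=R^2\Psi(R)$. The density $g$ is a superposition of indicators of centered intervals. It is therefore enough to prove that

$$
D(x)\triangleq\int_{-x}^x(\gamma-\sigma)\le0\qquad\text{for all }x\ge0.
$$

The function $D$ is odd, continuous and bounded, and $D\le0$ on $[R,\infty)$. If the claim fails, $D$ attains a positive maximum over $[0,\infty)$ at some $x_0\in(0,R)$.

With the principal square root, $\sqrt{R^2-\lambda^2}+i\lambda$ is bounded and holomorphic in the upper half-plane. Its real part has boundary values $\sigma$. Hence

$$
\sigma_y(\omega)=\operatorname{Re}\sqrt{R^2-(\omega+iy)^2}-y=\sigma(\omega)-y+O(y^2),
$$

uniformly for $|\omega|\le x_0$. Since $\gamma-\gamma_y\le y$, this gives

$$
D(x_0)-D_y(x_0)=\int_{-x_0}^{x_0}\big[(\gamma-\gamma_y)-(\sigma-\sigma_y)\big]\le O(y^2). \tag{5.1}
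$$

On the other hand, $D$ is odd and $P_y(x_0-x)\ge P_y(x_0+x)$ for $x\ge0$. Therefore

$$
D_y(x_0)=\int_0^\infty\big[P_y(x_0-x)-P_y(x_0+x)\big]D(x)\,dx\le D(x_0)\,\frac2\pi\arctan\frac{x_0}y.
$$

So the left side of (5.1) is at least $D(x_0)\frac2\pi\arctan(y/x_0)$. This contradicts (5.1) as $y\to0$. ∎

### 5.2. Localizing the sampling error

**Lemma 5.2.** *Let $\gamma\in\mathcal C$ and $\ell>0$.*

(i) *Let $\beta:\mathbb R\to[0,1]$ be smooth with $|\beta''|\le C/\ell^2$, and put $\tilde\gamma\triangleq(\gamma-\|\gamma\|_\infty\beta)_+$. Then $0\le\tilde\gamma\le\gamma$, with $\tilde\gamma=\gamma$ where $\beta=0$ and $\tilde\gamma=0$ where $\beta=1$. Moreover, $\tilde\gamma/\kappa\in\mathcal C$ for $\kappa=1+C\sqrt A/\ell$.*

(ii) *If $\gamma$ is supported in an interval of length $2\ell$, then $\|\partial_s\gamma_s\|_1\le8\ell$ for all $s>0$.*

*Proof.* (i) Only the last assertion needs proof. We have

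$$
|\beta_y(x)-\beta(x)|\le\frac y\pi\int_0^\infty\frac{|\beta(x+u)+\beta(x-u)-2\beta(x)|}{u^2}\,du\le\frac{Cy}\ell.
$$

With Lemma 4.3(i), this gives

$$
\gamma-\|\gamma\|_\infty\beta\le(\gamma-\|\gamma\|_\infty\beta)_y+\kappa y\le\tilde\gamma_y+\kappa y.
$$

The right side is nonnegative, so it also bounds $\tilde\gamma$.

(ii) The function $\partial_s\gamma_s$ has integral zero and is at least $-1$. By (1.2), it is nonnegative at distance $s$ or more from the interval. Hence $\|\partial_s\gamma_s\|_1\le2(2\ell+2s)$, which settles the case $s\le\ell$.

Lemma 4.3(i) gives $A\le4\ell\sqrt{A/\pi}$, that is, $A\le16\ell^2/\pi$. For $s\ge\ell$, therefore, $\|\partial_s\gamma_s\|_1\le A/s\le8\ell$. ∎

**Proposition 5.3.** *Let Assumption 2.1 hold. Let $I$ be an interval of length $\ell$, let $G=\sup_Ig$, and let $\varepsilon>0$. There is $Y_I$ with*

$$
\mathbb EY_I\le\frac{C\ell}N\Big(1+\frac G\varepsilon\Big)
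$$

*such that, for all $\gamma\in\mathcal C$,*

$$
\int_I\gamma\,d\nu_N\le\int_Ig\gamma+\varepsilon\int_{2I}\gamma+\Big(1+\frac{\sqrt A}\ell\Big)Y_I. \tag{5.2}
$$

*Proof.* We may assume $G>0$, since otherwise $\nu_N(I)=0$ almost surely. Suppose first that $\gamma$ vanishes outside $2I$. We bound the terms of (4.2), using $p\le\ell G$.

By Lemma 5.2(ii), $\|\gamma_{2y_0}-\gamma\|_1\le16\ell y_0$. Hence

$$
\int_Ig\,\gamma_{2y_0}\le\int_Ig\gamma+\frac{16\ell}N,\qquad\mathbb E\big[2y_0\nu_N(I)\big]\le\frac{2\ell}N.
$$

Split the last integral in (4.2) at $y_1\triangleq\max\{y_0,G/(N\varepsilon^2)\}$. For $s\ge y_1$, use (4.3) and (4.5) with $\varepsilon/2$. This part is at most $\varepsilon A/2$ plus a variable of mean at most

$$
\frac{CpG}{N^2y_1\varepsilon^3}\le\frac{C\ell G}{N\varepsilon}.
$$

For $s\le y_1$, inequality (4.4) and Lemmas 4.3(iii) and 5.2(ii) give $\|\partial_s\gamma_s\|_{4/3}\le C\ell^{1/2}(A/s)^{1/4}$. Put

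$$
X'\triangleq\ell^{1/2}\int_{y_0}^{y_1}s^{-1/4}Q(s)\,ds.
$$

This part is then at most

$$
CA^{1/4}X'\le\frac{\varepsilon A}2+C\varepsilon^{-1/3}(X')^{4/3}.
$$

Either $X'=0$, or $y_1=G/(N\varepsilon^2)$. In the second case, (4.1) and Minkowski's inequality give

$$
\big(\mathbb E(X')^4\big)^{1/4}\le4\ell^{1/2}(pG)^{1/4}N^{-1/2}y_1^{1/4}\le4\Big(\frac{\ell G}N\Big)^{3/4}\varepsilon^{-1/2}.
$$

Thus $\varepsilon^{-1/3}\,\mathbb E(X')^{4/3}\le C\ell G/(N\varepsilon)$.

We have shown that $\int_I\gamma\,d\nu_N\le\int_Ig\gamma+\varepsilon A+Y$ for all $\gamma\in\mathcal C$ vanishing outside $2I$, with $Y$ of the required mean.

For general $\gamma$, use Lemma 5.2(i) with $\beta=0$ on $I$ and $\beta=1$ outside $2I$. Apply the last inequality to $\tilde\gamma/\kappa$ and multiply by $\kappa$. ∎

### 5.3. Main results

**Theorem 5.4.** *Let Assumptions 2.1 and 2.2 hold, and let $K>K_c$. There is $Y$ with*

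$$
\mathbb EY\le C\Big(1+\sqrt N\int_{|\omega|>\sqrt N}g\Big)
$$

*such that, for all initial phases and all $T>0$,*

$$
\langle r^2\rangle_T^{1/2}\le r_\infty+\frac Y{\sqrt N}+\frac CT.
$$

*In particular, $\mathbb EY\le C$ whenever $g(\omega)=O(\omega^{-2})$. The statement is false with any smaller constant in place of $r_\infty$.*

*Proof.* Let $\gamma$ be the profile in Proposition 3.4. Since $r\le1$, both $A$ and $\|\gamma\|_\infty$ are at most $C$.

Let $J$ be the least integer with $2^J\ge\sqrt N$. Partition $[-2^J,2^J]$ into $[-1,1]$ and the intervals $\pm(2^{k-1},2^k]$, $1\le k\le J$. The doubles of these intervals have bounded overlap. Their lengths satisfy $\ell_I\ge1$ and $\sum_I\ell_I\le4\sqrt N$. By monotonicity of $g$,

$$
\sum_I\ell_I\sup_Ig\le2g(0)+2.
$$

Sum (5.2) over the partition, with $\varepsilon=N^{-1/2}$. On the rest of the line, use $\gamma\le C$. We obtain

$$
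\int\gamma\,d\nu_N\le\int g\gamma+\frac Y{\sqrt N},
$$

where $Y$ has the stated mean.

Let $R=K\langle r^2\rangle_T^{1/2}\le K$, so that $A=\pi R^2/2$. By (3.7) and Lemma 5.1,

$$
R^2\Big(\frac1K-\Psi(R)\Big)\le\frac Y{\sqrt N}+\frac{\log4}T.
$$

If $R>R_\infty$, then by (2.2) the left side is at least $cR_\infty^2(R-R_\infty)$. This proves the bound, after multiplying $Y$ by a constant. The last assertion is proved in Appendix A.2. ∎

**Theorem 5.5.** *Let Assumptions 2.1–2.3 hold, and let $K=K_c$. There is $Y$ with $\mathbb EY\le C$ such that, for all initial phases and all $T>0$,*

$$
\langle r^2\rangle_T\le\frac Y{N^{2/5}}+\frac C{\sqrt T}.
$$

*Proof.* Let $\gamma$ be the profile in Proposition 3.4; again $A\le C$. Put

$$
B\triangleq\int\min\{\omega^2,1\}\,\gamma(\omega)\,d\omega.
$$

At $K=K_c$ we have $K\langle r^2\rangle_T=g(0)A$. So (3.7) and Assumption 2.3 give

$$
c_0B\le\int\gamma\,d\nu_N-\int g\gamma+\frac{\log4}T. \tag{5.3}
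$$

By Lemma 4.3(i), the interval $|\omega|\le\sqrt{\pi A}/8$ carries at most half the mass of $\gamma$. Since $A\le C$, it follows that

$$
B\ge cA^2. \tag{5.4}
$$

We bound the right side of (5.3) separately on $[-1,1]$ and on its complement. Let $\eta\in(0,g(0)]$ be a small constant, fixed below in terms of $g$. Choose $w=2^{-J}\in(\frac12N^{-1/5},N^{-1/5}]$.

**1) The interval $[-1,1]$.** Partition it into $[-w,w]$ and the intervals $\pm(2^{k-1}w,2^kw]$, $1\le k\le J$. Apply Proposition 5.3 to each piece $I$, with $\varepsilon_I=\eta\ell_I^2$.

For a noncentral piece, $\min\{\omega^2,1\}\ge\ell_I^2/4$ on $2I$. The doubles have bounded overlap. Hence, with an absolute constant $C_1$,

$$
\sum_I\varepsilon_I\int_{2I}\gamma\le C_1\eta B+4\eta w^2A.
$$

Moreover, $\ell_I\ge w$ for every piece, and

$$
\sum_I\mathbb EY_I\le\sum_I\frac C{N\ell_I}\le\frac C{Nw}\le Cw^4.
$$

**2) The set $I=\{|\omega|>1\}$.** Use Lemma 5.2(i) with $\ell=1$, $\beta=1$ on $[-\frac12,\frac12]$, and $\beta=0$ on $I$. Then $\kappa\le C$ and $\int\tilde\gamma\le4B$. Apply Proposition 4.5 to $\tilde\gamma/\kappa$, with $G=g(0)$ and $\varepsilon=\eta$. Writing $y=2y_0$, we get

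$$
\int_I\gamma\,d\nu_N\le\int_Ig\,\tilde\gamma_y+4\eta B+CY_0,\qquad\mathbb EY_0\le\frac CN.
$$

It remains to remove the smoothing. Recall that $g_1=P_1*g$. By monotonicity, $g_1\ge g\int_0^1P_1=g/4$ on $I$. Also $\tilde\gamma_y-\tilde\gamma+\kappa y\ge0$ on $\mathbb R$. Therefore

$$
\int_Ig\,(\tilde\gamma_y-\tilde\gamma)\le4\int_{\mathbb R}g_1\,(\tilde\gamma_y-\tilde\gamma+\kappa y)=4\int_{\mathbb R}\tilde\gamma\,(g_{1+y}-g_1)+4\kappa y\le\frac CN.
$$

The last step uses $|\partial_sg_s|\le g(0)$ for $s\ge1$. Note that $\tilde\gamma=\gamma$ on $I$, and that $1/N\le Cw^4$.

**3) Conclusion.** Fix $\eta$ so that $(C_1+4)\eta\le c_0/2$. Insert both estimates in (5.3), absorb the terms in $B$, and use (5.4). We obtain a variable $Y'$ with $\mathbb EY'\le C$ such that

$$
A^2\le C\Big(w^2A+\big(w^4+w^3\sqrt A\big)Y'+\frac1T\Big).
$$

Comparing $A^2$ with the largest term on the right gives

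$$
A\le Cw^2\big(1+(Y')^{1/2}+(Y')^{2/3}\big)+CT^{-1/2}\le Cw^2(1+Y')+CT^{-1/2}.
$$

Since $A=\frac\pi2K^2\langle r^2\rangle_T$ and $w^2\le N^{-2/5}$, the theorem follows. ∎

## Appendix A

### A.1. Proof of (2.2)

Under Assumption 2.2, there is a measure $\Sigma$ on $(0,\infty)$, of mass $g(0)$, such that $g(\omega)=\Sigma((|\omega|,\infty))$ almost everywhere. Hence

$$
\Psi(R)=\int\psi(a/R)\,d\Sigma(a),\qquad\psi(t)\triangleq2\int_0^t\sqrt{(1-u^2)_+}\,du.
$$

Thus $\Psi$ is continuous and nonincreasing, with $\Psi(0)=1/K_c$. On $(0,\infty)$ it is continuously differentiable, and

$$
\Psi'(R)=-\frac2{R^2}\int_{(0,R)}a\sqrt{1-a^2/R^2}\,d\Sigma(a).
$$

If $\Psi(R)<\Psi(0)$, then $\Sigma((0,R))>0$, and so $\Psi'(R)<0$. Also $\Psi(R)\le1/R$, because $\int g=1$.

For $K>K_c$, the equation $\Psi=1/K$ therefore has exactly one solution $R_\infty$, and it lies in $(0,K]$. The derivative $\Psi'$ has a negative maximum on $[R_\infty,K]$. This gives (2.2).

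### A.2. Proof of Theorem 5.4: Supplement

Draw the pairs $(\theta_j(0),\omega_j)$ independently from Kuramoto's stationary state, defined as follows.

- If $|\omega|\le R_\infty$, the phase is $\arcsin(\omega/R_\infty)$.
- If $|\omega|>R_\infty$, the phase has density proportional to $1/|\omega-R_\infty\sin\theta|$.

This law is invariant under $\dot\phi=\omega-R_\infty\sin\phi$. The mean of $\sin\phi$ is zero because $g$ is even. Frequencies $|\omega|>R_\infty$ contribute nothing to the mean of $\cos\phi$, by the symmetry $\phi\mapsto\pi-\phi$. Hence $\mathbb Ee^{i\phi}=R_\infty\Psi(R_\infty)=r_\infty$.

Let $\phi_j$ solve this uncoupled equation with frequency $\omega_j$ and $\phi_j(0)=\theta_j(0)$. Set

$$
u\triangleq\frac1N\sum_j|\theta_j-\phi_j|,\qquad v\triangleq\Big|\frac1N\sum_je^{i\phi_j}-r_\infty\Big|.
$$

Then $\mathbb Ev(t)\le N^{-1/2}$ and $|Z-r_\infty|\le u+v$. Also $\dot u\le Ku+K|Z-r_\infty|\le2Ku+Kv$ almost everywhere. Gronwall's inequality gives

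$$
\mathbb E|Z(t)-r_\infty|\le e^{2Kt}N^{-1/2}.
$$

Take $T=(\log N)/(8K)$. Then $\langle r\rangle_T\to r_\infty$ in probability as $N\to\infty$, while both error terms in Theorem 5.4 tend to zero in probability. Since $\langle r\rangle_T\le\langle r^2\rangle_T^{1/2}$, no smaller constant can replace $r_\infty$. ∎
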